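\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\F}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Furstenberg sets and subfields of finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find, up to a factor $q^{o(1)}$, the least size of a subset of $\F_q^n$ with $q^c$ points on a $k$-plane in every direction, for all $n$, $k$ and $c$, when $\F_q$ has no large subfields or is a quadratic extension of such a field. In particular, the exponent that Zhang conjectured for prime fields is correct, in every dimension, precisely for the fields without large subfields. The main new idea is to split exponents into blocks of base-$p$ digits and to treat the resulting Hilbert functions as entropies.
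\end{abstract}

\maketitle

\section{Introduction}

The {\em Furstenberg set problem}, posed by Wolff~\cite{wolff} as a companion to the Kakeya conjecture, asks how small a subset of $\R^n$ can be if some line in each direction meets it in dimension at least $c$. Ren and Wang~\cite{rw} solved it in the plane. Our subject is the finite field version, in the general form given to it by Ellenberg and Erman~\cite{ee}.

\begin{question}\label{q:main}
Let $1\le k<n$. Write $K(q,n,k,m)$ for the least size of a set $S\subset\F_q^n$ such that every $k$-dimensional subspace has a translate containing at least $m$ points of $S$. For fixed $c\in(0,k]$, how does $K(q,n,k,q^c)$ grow with $q$?
\end{question}

Consider first the case of lines. Dvir's method~\cite{dvir} and a count of pairs of points give, respectively,
\begin{equation}\label{eq:old}
K(q,n,1,q^c)\gtrsim q^{cn}\qquad\text{and}\qquad K(q,n,1,q^c)\gtrsim q^{c+(n-1)/2}.
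\end{equation}
For prime $q$, Zhang~\cite{zhang} constructed examples of size $O(q^{c+(n-1)(1+c)/2})$ and conjectured that they are optimal. For $n=2$ this follows from the recent Szemer\'edi--Trotter theorem of Lewko~\cite{lewko} and Miao--Xie~\cite{mx}, and for $n=3$ it was proved by Pham, Shen, Tran and Xue~\cite[\S9.2]{pstx}. These arguments need the degrees of their polynomials to be smaller than the characteristic. Some hypothesis on the field is certainly required, since an example of Wolff attains both bounds in \eqref{eq:old} when $q=p^2$ and $c=1/2$.

For general $k$, Ellenberg and Erman proved that $K(q,n,k,q^c)\gtrsim q^{cn/k}$. Dhar, Dvir and Lund~\cite[Theorem 2]{ddl} then showed that
\begin{equation}\label{eq:ddl}
K(q,n,k,m)\ge(1-\epsilon)mq^{n-k}\qquad\text{if $k\ge2$ and $2^{n+7-k}\epsilon^{-2}q\le m\le q^k$}.
\end{equation}
Any set of $mq^{n-k}$ points has the required property, so \eqref{eq:ddl} answers Question~\ref{q:main} for $c>1$. What remains is the range $c\le1$, in which the answer depends on the field.

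We say that a sequence of finite fields $\F_q$, with $q\to\infty$, has \defi{no large subfields} if all their proper subfields have $q^{o(1)}$ elements. The prime fields form one such sequence. Another consists of the fields $\F_{2^N}$ with $N$ prime.

\begin{thm}\label{th:main}
Fix $1\le k<n$. Along a sequence of finite fields with $q\to\infty$, the formula
\begin{equation}\label{eq:main}
K(q,n,k,q^c)=q^{\,c+(n-k)\min\{1,\,(1+c)/2\}+o(1)}
\end{equation}
holds for every $c\in(0,k]$ if and only if the sequence has no large subfields.
\end{thm}

So Zhang's exponent is correct in all dimensions, and it does not depend on the characteristic being large. We can also allow some subfields. For a fixed $e\ge1$, a sequence has \defi{type $e$} if $q=Q^e$, where the fields $\F_Q$ have no large subfields.

\begin{thm}\label{th:type}
Fix $1\le k<n$ and a sequence of fields of type $e$.
\begin{enumerate}
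\item Formula \eqref{eq:main} holds for $1-1/e<c\le k$. If $e\ge2$, it fails at $c=1-1/e$.
\item If $e=2$ and $0<c\le1/2$, then $K(q,n,k,q^c)=q^{c+(n-k)/2+o(1)}$.
\end{enumerate}
\end{thm}

This settles the exponent for $q=p^2$, and the answer is discontinuous. As soon as $c$ passes the value $1/2$ in Wolff's example, the exponent jumps by $(n-k)/4$.

Both theorems come from an estimate for lines in which any number of directions is allowed. Put
\[
\gamma(\ell,c)=c\lfloor\ell\rfloor+\min\{c,\ \ell-\lfloor\ell\rfloor\}.
\]

\begin{thm}\label{th:lines}
Fix a sequence of fields of type $e$, and let $1-1/e<c\le1$ and $0\le\ell\le n-1$. Suppose that $S\subset\F_q^n$ has at least $q^{c-o(1)}$ points on each of $q^{\ell+o(1)}$ lines with distinct directions. Then
\[
|S|\ge q^{\,c+(\ell+\gamma(\ell,c))/2-o(1)}.
\]
\end{thm}

The exponent is best possible for all these $c$ and $\ell$; see Example~\ref{ex:lattice}.

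\begin{rem}
The bound $q^{cn/k}$ of \cite{ee} holds for all $0$-dimensional schemes, and a fat point attains it. Thus \eqref{eq:main} is false for schemes whenever $c<k$. We do use a form of the dilation degeneration of \cite{ee}, but we apply it only to selected Frobenius twists of the coordinates.
\end{rem}

\begin{rem}
Our proofs use compactness and give no rate for the terms $o(1)$. They leave open the range $c<1-1/e$ for $e\ge3$, as well as sequences of fields with an unbounded number of large subfields.
\end{rem}

Section~\ref{sec:notation} fixes conventions, and Section~\ref{sec:sketch} outlines the argument. Sections~\ref{sec:rho} and~\ref{sec:free} develop the tools for small characteristic. Theorem~\ref{th:lines} is proved in Section~\ref{sec:small} for small characteristic and in Section~\ref{sec:large} for large characteristic. We pass to $k$-planes in Section~\ref{sec:kplane} and give the constructions in Section~\ref{sec:examples}.

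\section{Notation and Background}\label{sec:notation}

We write $q=p^N$ and $d=n-1$, and $\Fb$ denotes an algebraic closure of $\F_q$.

\subsection{Limits}
The fields, and the sets and polynomials over them, depend on a suppressed index. It is enough to prove Theorem~\ref{th:lines} with limits taken along an arbitrary nonprincipal ultrafilter on the indices, and we fix one. Until the end of Section~\ref{sec:large}, assertions are meant to hold for a set of indices in the ultrafilter. We put $\ex M=\lim\log_qM$, the coarse dimension of \cite{hru}. A subset $X'$ of a finite set $X$ is \defi{thick} if $\ex|X'|=\ex|X|$. When a thick set is cut into $q^{o(1)}$ pieces, the largest piece is thick.

By \defi{diagonalization} we mean the countable saturation of ultraproducts: given countably many conditions, each tested index by index, if any finitely many can be met simultaneously then all of them can. For instance, thickness is the conjunction of the conditions $|X'|\ge q^{-1/i}|X|$.

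\begin{lemma}\label{lem:reg}
Let $\phi_1,\phi_2,\dots$ be bounded real functions on the thick subsets of $X$, each monotone under inclusion. There is a thick $X^*\subset X$ such that every $\phi_i$ is constant on the thick subsets of $X^*$.
\end{lemma}

\begin{proof}
We may assume that the functions are nondecreasing and that each is listed infinitely often. Starting from $X_0=X$, choose a thick $X_i\subset X_{i-1}$ at which $\phi_i$ is within $1/i$ of its infimum over the thick subsets of $X_{i-1}$. By diagonalization, some thick set $X^*$ lies in every $X_i$.
\end{proof}

Along the ultrafilter, a sequence of type $e$ falls into one of two cases. In \defi{large characteristic} we have $q=p^e$. In \defi{small characteristic} we have $N=eN'$, where $N'>1$ and the least prime factor of $N'$ tends to infinity; in particular $p=q^{o(1)}$.

\subsection{Incidences}
In Theorem~\ref{th:lines} we may permute the coordinates and keep a fraction $1/n$ of the lines, so that each line has the form
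\[
\{(t,y): y=b+ta\},\qquad a,b\in\F_q^d.
\]
Since the directions are distinct, $b$ is a function of $a$. We identify the family with its set $\Lambda\subset\F_q^d$ of slopes. On each line choose exactly $m$ points of $S$, where $\ex m=c$, and let $X$ be the set of the resulting pairs $(a,t)$. Write $T_a=\{t:(a,t)\in X\}$. Then
\begin{equation}\label{eq:X}
\ex|\Lambda|=\ell,\qquad \ex|X|=\ell+c,\qquad |T_a|\le m.
\end{equation}
These properties survive if $X$ is replaced by a thick subset and $\Lambda$ by the set of lines that still occur. They imply that the largest $T_a$ has $\ex|T_a|=c$.

\subsection{Degrees and Hilbert functions}
The degree of an algebraic set over $\Fb$ is the sum of the degrees of its components. Sets and polynomials of degree $q^{o(1)}$, in a fixed number of variables, are said to have \defi{low degree}. By B\'ezout's inequality~\cite{heintz}, sets of low degree are preserved by intersections, and by taking preimages and closures of images under polynomial maps of low degree. If $Y$ is irreducible, the polynomials of degree at most $D$ restrict to a space of functions on $Y$ of dimension at most
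\begin{equation}\label{eq:chardin}
\deg Y\binom{D+\dim Y}{\dim Y};
\end{equation}
see \cite{chardin}. For finite sets we need a bound in the other direction.

\begin{lemma}\label{lem:hilb}
Let $Z\subset\F_q^d$ with $\ex|Z|=\ell$, and let $\ex D=\beta\le1$. The polynomials of degree less than $D$ in each variable restrict to a space of functions on $Z$ of dimension at least $q^{\gamma(\ell,\beta)-o(1)}$.
\end{lemma}

\begin{proof}
Fix a term order. The ideal of $Z$ has $|Z|$ standard monomials. They are independent on $Z$, they have degree less than $q$ in each variable, and their divisors are standard. By dyadic pigeonholing, their exponent vectors include a rectangular grid with a corner at the origin and sides $q^{h_i+o(1)}$, where $0\le h_i\le1$ and $\sum h_i=\ell$. The dimension in question therefore has exponent at least $\sum\min(h_i,\beta)$. This concave function of $(h_i)$ is smallest at a vertex of its domain, where it equals $\gamma(\ell,\beta)$.
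\end{proof}

\section{Sketch of the proof}\label{sec:sketch}

Let $q^w$ be the number of lines through a typical point of $S$. Theorem~\ref{th:lines} amounts to the inequality
\[
\gamma(\ell,c)+2w\le\ell.
\]
We prove it by building a space of functions on $\Lambda$ whose dimension has exponent at least $\gamma(\ell,c)+2w$.

In small characteristic, the equation $y=b+ta$ has many Frobenius twists $y^{p^i}=b^{p^i}+t^{p^i}a^{p^i}$. We place the $i$th twist at the point $i/N$ of a circle. A part $I$ of the circle then selects those powers of a function whose exponents have all their nonzero base-$p$ digits in $I$. The logarithms of the dimensions of the spaces so obtained obey the basic inequalities of entropy.

The set $T_a$ is large enough that the digits of $t$ in a part $J$ of measure nearly $c$ behave like indeterminates. Sending them to infinity turns $y$ into $a$, so the digits of $y$ in $J$ contribute about $\gamma(\ell,c)$. Now suppose that the digits of $t$ in a short arc $I_i$ can be adjoined to those in $J$ without creating a relation. On $I_i$, the pair $(a,b)$ then contributes at least twice what $a$ contributes among the lines through a point: once through $y$, and once more through $a$ when $y$ is known. If such arcs nearly fill the complement of $J$, they add up to $2w$. They need not be independent of one another.

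Subfields can prevent the existence of these arcs. If $t$ lies in a subfield, its digits repeat around the circle. We show that under our hypotheses every relation involves infinitely many points of the circle. Punching a few random holes in $J$ therefore destroys almost all of the relevant relations.

In large characteristic there are too few digits, and we use derivatives. We give the slope variable its own degree bound, an idea due to Lewko~\cite{lewko} and also used in \cite{pstx}. The resulting Hilbert function grows at a rate no smaller than the dimension of a certain tangent space. That tangent space turns out to be at least twice as large as the one attached to the lines through a point, which again gives $2w$.

\section{The function $\rho$}\label{sec:rho}

In Sections~\ref{sec:rho}--\ref{sec:small} the characteristic is small. In this section $X$ is any set of size $q^{O(1)}$, equipped with a fixed finite list of functions $X\to\F_q$. For subspaces $A,B$ of the algebra $\Fb^X$, we write $AB$ for the span of all products.

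\subsection{Digits}
A \defi{region} is a finite union of arcs of $\T=\R/\Z$, and $|I|$ denotes the length of a region $I$. For a function $f$ on our list, $f^{p^i}$ depends only on $i$ modulo $N$. Let $f_I$ be the span of the monomials
\[
\prod_{i\in\Z/N:\ i/N\in I}\bigl(f^{p^i}\bigr)^{\epsilon_i},\qquad 0\le\epsilon_i<p.
\]
There are $q^{|I|+o(1)}$ of them. If $I$ is an arc with first digit $i$, then $f_I$ consists of the polynomials in $f^{p^i}$ of degree less than some $D=q^{|I|+o(1)}$. In particular, $f_\T$ is the algebra of all functions of $f$. If $f$ is a vector, $f_I$ means the product of the spaces attached to its coordinates.

A \defi{box} is a finite product of spaces $f_I$. For boxes $A$ and $B$ we put
\[
\rho(A)=\ex\dim A,\qquad \rho(A\mid B)=\rho(AB)-\rho(B).
\]
For fixed $r$, the space $B^r$ lies in the sum of boundedly many monomial multiples of $B$. Hence $\rho(B^rC)=\rho(BC)$, and so
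\begin{equation}\label{eq:absorb}
A\subset B^r\quad\Longrightarrow\quad\rho(ABC)=\rho(BC).
\end{equation}
For a scalar function $f$ we have $0\le\rho(f_I\mid A)\le|I|$. Thus $\rho$ is a Lipschitz function of the endpoints of the arcs involved.

We call $X$ \defi{regular} if $\rho$ is unchanged by restriction to any thick subset. By Lemma~\ref{lem:reg}, applied to the boxes with rational endpoints, every $X$ has a regular thick subset.

\subsection{Submodularity}
The first paragraph of the next proof is Petridis's argument~\cite{petridis}, in the linear form due to Lecouvey~\cite{lecouvey}.

\begin{prop}\label{prop:sub}
If $X$ is regular, then $\rho(A\mid BC)\le\rho(A\mid B)$ for all boxes $A,B,C$.
\end{prop}

\begin{proof}
Put $A'=AB$, and choose a nonzero subspace $B'\subset B$ minimizing $\kappa=\dim A'B'/\dim B'$. Then $\kappa\le\dim AB^2/\dim B$. Since $1\in C$ and $\Fb$ is infinite, $C$ has a basis $c_1,c_2,\dots$ of nowhere vanishing functions. Let $C_i$ be the span of the first $i$ of them, and let $B_i=\{f\in B':fc_i\in B'C_{i-1}\}$. Then $A'B_ic_i\subset A'B'C_{i-1}$, so
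\begin{align*}
\dim A'B'C_i-\dim A'B'C_{i-1}&\le\dim A'B'-\dim A'B_i\\
&\le\kappa(\dim B'-\dim B_i)=\kappa(\dim B'C_i-\dim B'C_{i-1}).
\end{align*}
Summing gives $\dim A'B'C\le\kappa\dim B'C$.

Let $X_1$ be the union of the supports of the elements of $B'$. Some element of $B'$ is nonzero on all of $X_1$, and $B'C$ is a subspace of $BC$ vanishing outside $X_1$. Therefore
\[
\dim ABC|_{X_1}\le\frac{\dim AB^2}{\dim B}\bigl(\dim BC-\dim BC|_{X\setminus X_1}\bigr).
\]
Repeat this step on $X\setminus X_1$, and continue until the union $X'$ of the removed sets is at least half of $X$. Let $X''$ be the last set to which the step was applied; it too is at least half of $X$. The differences telescope, and we obtain
\[
\dim ABC|_{X'}\cdot\dim B|_{X''}\le\dim AB^2\cdot\dim BC.
\]
By regularity and \eqref{eq:absorb}, this says that $\rho(ABC)+\rho(B)\le\rho(AB)+\rho(BC)$.
\end{proof}

In particular, $I\mapsto\rho(f_I\mid A)$ is a submodular function of the region $I$. We also get a version of Shearer's inequality.

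\begin{cor}\label{cor:shearer}
If $X$ is regular, then $\rho(f_I)\ge|I|\,\rho(f_\T)$ for every region $I$.
\end{cor}

\begin{proof}
Taking $p$th powers is a semilinear automorphism of $\Fb^X$ which shifts the digits by one. Hence $\rho(f_{I+\theta})$ does not depend on $\theta\in\T$. Cut $\T$ into $M$ equal arcs $C_i$, and put $\rho_i=\rho(f_{C_i}\mid f_{C_1}\cdots f_{C_{i-1}})$. These numbers add up to $\rho(f_\T)$. By Proposition~\ref{prop:sub}, $\rho(f_{I+\theta})$ is at least the sum of those $\rho_i$ for which $C_i\subset I+\theta$. Average over $\theta$ and let $M\to\infty$.
\end{proof}

\section{Criteria for independence of digits}\label{sec:free}

\subsection{Finitely many twists}
The next proposition is the only place in Sections~\ref{sec:rho}--\ref{sec:small} where the prime factors of $N$ matter. Given a finite set $\Sigma\subset\T$, choose integers $n_\sigma\ge0$ with $n_\sigma/N\to\sigma$ in $\T$, and put
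\[
\iota_\Sigma(t)=\bigl(t^{p^{n_\sigma}}\bigr)_{\sigma\in\Sigma}.
\]

\begin{prop}\label{prop:sparse}
Let $T\subset\F_q$ with $\ex|T|=c>1-1/e$. Then no nonzero polynomial of low degree vanishes on $\iota_\Sigma(T)$.
\end{prop}

The degree computation in the proof is modeled on the study of fixed fields of twisted Frobenius maps in \cite{chp}.

\begin{proof}
Choose a multiple $j$ of $e$ such that $H=\frac1j\Z/\Z$ contains the torsion of the group generated by $\Sigma$. Then $\Sigma$ and $H$ generate a group $\Gamma=H\oplus\Z^g$. For finite $\Sigma'\subset\Gamma$, let $\rk\Sigma'$ be the least dimension of an algebraic set of low degree containing $\iota_{\Sigma'}(T)$. This does not depend on the $n_\sigma$, since two choices differ by coordinatewise Frobenius maps of low degree and their inverses. By Lemma~\ref{lem:reg} we may assume that $T$ is regular for the function $t$, and that $\rk$ is unchanged when $T$ is replaced by a thick subset.

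Passing to a component, we find an irreducible $Y$ of low degree and of dimension $\rk\Sigma'$ which contains $\iota_{\Sigma'}(T')$ for some thick $T'$. It has the following property:
\begin{equation}\label{eq:minimal}
\text{every algebraic set of low degree containing $\iota_{\Sigma'}(T')$ contains $Y$.}
\end{equation}
Otherwise its intersection with $Y$ would have low degree and smaller dimension. It follows that the rank of a subset of $\Sigma'$ is the dimension of the corresponding projection of $Y$. So $\rk$ is a transcendence degree, and in particular it is submodular. It is also invariant under translation, because Frobenius conjugation preserves the degree and dimension of an algebraic set.

{\em We claim that $j/e$ divides $\rk\Sigma'$ whenever $\Sigma'$ is a union of cosets of $H$.} Since $N'$ is prime to $j$, there is an $\alpha\in\{1,\dots,j\}$ with $\alpha N'\equiv-1\pmod j$, and $\alpha$ is constant along the ultrafilter. Put $u=e(\alpha N'+1)/j$. Then $ju=\alpha N+e$, and $u/N$ tends to the generator $\alpha/j$ of $H$. On a coset $\sigma+H$ we may therefore use the integers $n_\sigma+iu$ with $0\le i<j$. Let $\Psi$ be the morphism which acts on the coordinates of each coset by
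\[
(x_0,\dots,x_{j-1})\longmapsto(x_1,\dots,x_{j-1},x_0^{p^e}),
\]
and let $\tau$ be conjugation by the automorphism $z\mapsto z^{p^u}$ of $\Fb$. These two maps agree on $\iota_{\Sigma'}(\F_q)$. Now $\Psi$ has low degree, and $\tau Y$ has the same degree as $Y$. Applying \eqref{eq:minimal} to $\Psi^{-1}(\tau Y)$, and using that $\Psi$ is finite, we get $\Psi(Y)=\tau Y$.

Since $\Psi$ is defined over $\F_p$, the morphisms $\Psi\colon\tau^iY\to\tau^{i+1}Y$ are conjugate, and so have a common degree $\Delta$. The composite of $j$ of them raises every coordinate to the power $p^e$, so it has degree $p^{e\dim Y}$. Thus $\Delta^j=p^{e\dim Y}$, and the claim follows.

Suppose now that the proposition fails, so that $\rk\Sigma<|\Sigma|$. Then $\rk(H+F_0)<j|F_0|$ for some finite $F_0\subset\Z^g$. When the cosets $H+v$ with $v\in F_0$ are adjoined in lexicographic order, some $H+v_0$ raises the rank by less than $j$, and hence by at most $j-j/e$. Do the same for a large cube $F\subset\Z^g$. By submodularity and translation invariance, each $v\in F$ with $F_0+v-v_0\subset F$ raises the rank by at most $j-j/e$. The proportion of other $v$ tends to zero as $F$ grows. As $c>1-1/e$, we can fix $\Sigma'=H+F$ with $\rk\Sigma'<c|\Sigma'|$.

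Finally, let $I=\Sigma'+[0,h]$, with $h>0$ so small that these arcs are disjoint. Take the $n_\sigma$ to be their first digits. The elements of $t_I$ are then polynomials of degree at most $q^{h+o(1)}$ in $\iota_{\Sigma'}(t)$. So \eqref{eq:chardin} and regularity give $\rho(t_I)\le h\rk\Sigma'<c|I|$, contradicting Corollary~\ref{cor:shearer}.
\end{proof}

\subsection{Free sets}
We return to the incidence set $X$ of \eqref{eq:X}, and we assume, as we may, that it is regular for $t$ and the coordinates of $a$, $b$ and $y$. Note that $\rho(a_\T)=\ell$ and $\dim t_Ia_\T=\sum_a\dim t_I|_{T_a}$. The \defi{defect}
\[
\delta(I)=|I|-\rho(t_I\mid a_\T)
\]
is nonnegative and supermodular, and $0\le\delta(I')-\delta(I)\le|I'\setminus I|$ when $I\subset I'$. A line $a$ has a \defi{relation on $I$} if the monomials defining $t_I$ are linearly dependent on $T_a$.

\begin{lemma}\label{lem:relation}
Let $I$ be a closed region, and let $h>0$ with $I+[0,h]\ne\T$.
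\begin{enumerate}
\item If $\delta(I)>0$, then the lines with a relation on $I$ carry a thick subset of $X$.
\item If the lines with a relation on $I$ carry a thick subset of $X$, then $\delta(I+[0,h])\ge h$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $q^{\ell-\delta(I)+o(1)}$ lines have no relation on $I$, and each carries at most $m$ incidences. This proves (1).

For (2), write $I^+=I+[0,h]$. The space $t_{I^+}$ is the image of a space $P$ of polynomials, with one variable $x_\alpha$ for each component $\alpha$ of $I^+$ and with degrees less than certain numbers $D_\alpha$. The last stretch of length $h$ in each component contains no point of $I$ in its interior. So a relation on $I$ is a nonzero polynomial of degree at most $q^{-h+o(1)}D_\alpha$ in each $x_\alpha$. Its multiples in $P$ have codimension at most $q^{-h+o(1)}\dim P$. Summing over the lines with a relation and using regularity, we find $\rho(t_{I^+}a_\T)\le\ell+|I^+|-h$.
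\end{proof}

A compact set $Z\subsetneq\T$ is \defi{free} if $\delta(U)=0$ for some region $U$ which is a neighborhood of $Z$.

\begin{lemma}\label{lem:free}
Compact subsets of $(0,c)$ are free, and so are finite subsets of $\T$. Moreover, let $Z_1,Z_2\subset(0,c)$ be compact and let $x\notin[0,c]$. If neither $Z_1\cup\{x\}$ nor $Z_2\cup\{x\}$ is free, then $(Z_1\cap Z_2)\cup\{x\}$ is not free.
\end{lemma}

\begin{proof}
The polynomials in $t$ of degree less than $D$ have rank $\min(D,|T_a|)\ge|T_a|\min(D/m,1)$ on $T_a$. Hence $\delta([0,c))=0$, which gives the first assertion.

Suppose that a finite set $\Sigma$ is not free. For each small $h>0$, Lemma~\ref{lem:relation}(1) supplies a line with $\ex|T_a|=c$ and with a relation on $\Sigma+[-h,h]$. By diagonalization we may take $h=o(1)$. The relation then has low degree, contrary to Proposition~\ref{prop:sparse}.

For the last assertion, let $h$ be small and put $U_i=(Z_i\cup\{x\})+[-h,4h]$. The two parts of Lemma~\ref{lem:relation}, applied to $(Z_i\cup\{x\})+[-h,h]$, give $\delta(U_i)\ge3h$. Only an arc of length $5h$ in $U_1\cup U_2$ lies outside $(0,c)$, so $\delta(U_1\cup U_2)\le5h$. By supermodularity $\delta(U_1\cap U_2)\ge h$. Every neighborhood of $(Z_1\cap Z_2)\cup\{x\}$ contains $U_1\cap U_2$ once $h$ is small enough.
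\end{proof}

\begin{prop}\label{prop:holes}
Let $0<\epsilon<1$. There are a closed region $J\subset(0,c)$ and disjoint closed arcs $I_1,\dots,I_\nu$ outside $[0,c]$ such that each $J\cup I_i$ is free, and
\[
|J|\ge c-\epsilon,\qquad\sum|I_i|\ge1-c-\epsilon.
\]
\end{prop}

\begin{proof}
Cut $[0,c]$ into $M$ equal closed cells. Delete the first and the last, and delete each of the others independently with probability $\epsilon/4$. Let $J$ be the union of the remaining cells.

Fix $x\notin[0,c]$. We claim that $J\cup\{x\}$ is free with probability tending to $1$ as $M\to\infty$. Consider the compact sets $Z\subset(0,c)$ for which $Z\cup\{x\}$ is not free. If there are none, there is nothing to prove. Otherwise let $Z_x$ be their intersection. By Lemma~\ref{lem:free} and compactness, $Z_x\cup\{x\}$ is not free, so $Z_x$ is infinite. Any $r$ given points of $Z_x$ all lie in $J$ with probability at most $(1-\epsilon^2/16)^r$, once $M$ is large. Hence the probability that $Z_x\subset J$ tends to zero, proving the claim.

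For each $J$, the set $G_J$ of those $x\notin[0,c]$ for which $J\cup\{x\}$ is free is open. By bounded convergence, its expected measure tends to $1-c$. The expected value of $c-|J|$ is at most $\epsilon/4+2/M$. So we can fix $J$ with $(c-|J|)+(1-c-|G_J|)<\epsilon/2$. Each point of $G_J$ is interior to a closed arc whose union with $J$ is free. Cover a large compact subset of $G_J$ by finitely many such arcs, and trim them to make them disjoint.
\end{proof}

\section{Proof of Theorem~\ref{th:lines} in small characteristic}\label{sec:small}

On a free region we can send $t$ to infinity, as in the last step of Dvir's proof, while leaving the other digits in place.

\begin{lemma}\label{lem:degenerate}
Let $J,J'$ be disjoint closed regions with $J\cup J'$ free. Let $A=t_Jy_JA_0$, where $A_0$ is a box involving only $a$ and $b$. Then
\[
\rho(A\,t_{J'}y_{J'})\ge\rho(A\,t_{J'}a_{J'}).
\]
\end{lemma}

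\begin{proof}
Components of length zero may be ignored. Choose $h>0$ so small that $\delta((J\cup J')+[0,2h])=0$ and the enlarged components remain disjoint. By Lemma~\ref{lem:relation}(2), the lines with a relation on $(J\cup J')+[0,h]$ do not carry a thick set. We discard them, which does not change $\rho$.

For each component $\alpha$ of $J\cup J'$, let $i_\alpha$ be its first digit, let $D_\alpha$ be the number of monomials defining $t_\alpha$, and introduce an indeterminate $x_\alpha$. The substitution $x_\alpha=t^{p^{i_\alpha}}$ defines a map $\Fb[x]^\Lambda\to\Fb^X$. Since the remaining lines have no relation on the enlarged region, this map is injective on the elements of degree less than $nD_\alpha$ in each $x_\alpha$. Lift our two spaces to $\Fb[x]^\Lambda$ by writing
\[
y^{p^{i_\alpha}}=b^{p^{i_\alpha}}+x_\alpha a^{p^{i_\alpha}}.
\]
The lifts satisfy the degree bound just stated, so their dimensions are those of the original spaces.

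Each lift has the form $PG$, where $P$ lifts $t_{J\cup J'}$ and $G$ lifts the product of the other factors. Let $g$ be the dimension of the span of $G$ over $\Fb(x)$. Then
\[
g\prod D_\alpha\le\dim_{\Fb}PG\le g\prod(nD_\alpha),
\]
where the upper bound holds because the projection to some $g$ coordinates is injective on that span. So it is enough to compare the two values of $g$. For $\alpha\subset J'$, we can replace $b^{p^{i_\alpha}}+x_\alpha a^{p^{i_\alpha}}$ by $x_\alpha^{-1}b^{p^{i_\alpha}}+a^{p^{i_\alpha}}$ without changing the span. Setting $x_\alpha^{-1}=0$ for these $\alpha$ turns the generators of the first span into those of the second, and specialization cannot increase the rank of a matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lines} in small characteristic]
Take $J$ and the $I_i$ from Proposition~\ref{prop:holes}, and let $I=\bigcup I_i$. The box $C=t_\T y_\T$ consists of the functions of the point $(t,y)$, so $\rho(C)\le\ex|S|$. Put
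\[
w=\rho(a_\T\mid C)=\ell+c-\rho(C).
\]
We must show that $2w\le\ell-\gamma(\ell,c)$.

Define
\[
A_i=t_Jy_J\prod_{j<i}a_{I_j}b_{I_j},\qquad C_i=C\prod_{j<i}a_{I_j},\qquad w_i=\rho(a_{I_i}\mid C_i).
\]
For any region $R$, the equation $y=b+ta$ gives $y_R\subset(t_Ra_Rb_R)^d$ and $b_R\subset(t_Ra_Ry_R)^d$. In particular $A_it_{I_i}y_{I_i}$ lies in a fixed power of $C_i$. Using \eqref{eq:absorb} and Proposition~\ref{prop:sub} throughout, and Lemma~\ref{lem:degenerate} in the third line, we obtain
\begin{align*}
\rho(A_{i+1})-\rho(A_i)&\ge\rho(a_{I_i}b_{I_i}\mid A_it_{I_i})\\
&=\rho(y_{I_i}\mid A_it_{I_i})+\rho(a_{I_i}\mid A_it_{I_i}y_{I_i})\\
&\ge\rho(a_{I_i}\mid A_it_{I_i})+\rho(a_{I_i}\mid A_it_{I_i}y_{I_i})\ \ge\ 2w_i.
\end{align*}
The $w_i$ add up to $\rho(a_I\mid C)$. Since $b$ is a function of $a$, the box $A_{\nu+1}$ lies in a fixed power of $t_Ja_\T$, and $\rho(t_Ja_\T)=|J|+\ell$. Summing over $i$ therefore gives
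\begin{equation}\label{eq:sum}
2\rho(a_I\mid C)\le|J|+\ell-\rho(t_Jy_J).
\end{equation}

For every region $R$ we have $\rho(t_J\mid a_R)\ge\rho(t_J\mid a_\T)=|J|$. Combining this with Lemma~\ref{lem:degenerate} for the pair $(\emptyset,J)$, we get
\begin{align}
\rho(t_Jy_J)&\ge|J|+\rho(a_J)\ge|J|+\gamma(\ell,c)-d\epsilon,\label{eq:J}\\
\rho(t_Jy_Ja_I)&\ge|J|+\rho(a_{I\cup J})\ge|J|+\ell-2d\epsilon.\label{eq:IJ}
\end{align}
In \eqref{eq:J} we used the bound $\rho(a_{[0,c)})\ge\gamma(\ell,c)$ from Lemma~\ref{lem:hilb}. By \eqref{eq:sum} and \eqref{eq:J},
\[
2\rho(a_I\mid C)\le\ell-\gamma(\ell,c)+d\epsilon,
\]
while \eqref{eq:IJ} gives
\[
w-\rho(a_I\mid C)=\rho(a_\T\mid Ca_I)\le\rho(a_\T\mid t_Jy_Ja_I)\le2d\epsilon.
\]
Thus $2w\le\ell-\gamma(\ell,c)+5d\epsilon$, and $\epsilon$ was arbitrary.
\end{proof}

\section{Proof of Theorem~\ref{th:lines} in large characteristic}\label{sec:large}

Now $q=p^e$. Fix $\beta$ with $1-1/e<\beta<c$, and put $B=q^\beta$. We work in $\Fb[x,a,b]=\Fb[x,y,a]$, where $x$ is a single variable and $y=b+xa$. For $E\ge1$, let $\cP_E$ be the space of polynomials which, when written in $x,y,a$, have degree at most $BE$ in $(x,y)$ and at most $E$ in $a$. Partial derivatives are always taken in the coordinates $(x,a,b)$. Those in $a$ and $b$ preserve $\cP_E$, while $\partial_x\cP_E\subset\cP_{E+1}$. We write $dF$ for the differential in the $2d$ variables $(a,b)$.

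Evaluating $F\in\cP_E$ at a line $(a,b)$ gives an element of $\Fb[x]$ of degree at most $BE$. If that element is zero, $F$ \defi{vanishes} at the line. For $h\ge0$ we define two invariants of $\Lambda$:
\begin{itemize}
\item $\Phi(h)=\ex g$, where $g$ is the dimension of the span of $\cP_{q^h}$ in $\Fb(x)^\Lambda$;
\item $\omega(h)$ is the largest $r$ such that, at every line of $\Lambda$, the differentials of the elements of $\cP_{q^h}$ vanishing on $\Lambda$ have rank at least $r$ over $\Fb(x)$.
\end{itemize}
Both are nondecreasing in $h$. So $\omega$ has finitely many jumps, and we call $h>0$ \defi{ordinary} if $\omega$ is constant near $h$. The function $\Phi$ is Lipschitz, because $\cP_{ME}$ lies in the sum of $O(M^{2d+1})$ monomial multiples of $\cP_E$. Both invariants are monotone in $\Lambda$. By Lemma~\ref{lem:reg}, applied at rational $h$, we may assume that passing to a thick subset of $\Lambda$ changes neither $\Phi$ nor the values of $\omega$ at ordinary points.

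Dividing $y$ by $x$ and setting $x^{-1}=0$ turns polynomials in $y$ into polynomials in $a$. So Lemma~\ref{lem:hilb} shows that
\begin{equation}\label{eq:ends}
\Phi(0)\ge\gamma(\ell,\beta),\qquad\Phi(h)=\ell\quad\text{for }h\ge1-\beta.
\end{equation}

In the next two lemmas $h$ is ordinary, $E=q^h$ and $r=\omega(h)$. By taking general linear combinations, we choose $F_1,\dots,F_r\in\cP_E$ which vanish on $\Lambda$ and have independent differentials at every line of $\Lambda$.

\subsection{Growth of the Hilbert function}

\begin{lemma}\label{lem:growth}
For all sufficiently small $\theta>0$ we have $\Phi(h+\theta)\ge\Phi(h)+(2d-r)\theta$.
\end{lemma}

\begin{proof}
Choose an ordinary $h'>h$ with $\omega(h')=r$. No thick subset of $\Lambda$ has $\omega(h')>r$. By diagonalization there is a $\kappa>0$ such that the same holds for all subsets of size at least $q^{-\kappa}|\Lambda|$. Let $0<\theta<\min(h'-h,\kappa,1/e)$, and put $\mu=\lfloor q^\theta\rfloor<p$.

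Set $\Lambda_0=\Lambda$. Let $\Lambda_{i+1}$ consist of the lines of $\Lambda_i$ at which the differentials of the elements of $\cP_{q^{h'}}$ vanishing on $\Lambda_i$ have rank exactly $r$. Each step removes fewer than $q^{-\kappa}|\Lambda|$ lines, so $\Lambda_\mu$ is thick. Some fixed $r\times r$ minor $\Delta$ of the Jacobian of the $F_i$ is nonzero at every line of a thick set $\Lambda'\subset\Lambda_\mu$. Let $z_1,\dots,z_u$, with $u=2d-r$, be the coordinates among $(a,b)$ whose columns do not occur in $\Delta$. At each line of $\Lambda'$, the equations $F_i=0$ define a smooth germ over $\Fb(x)$ with local coordinates $z_j$.

Let $\cD_jG$ be the minor of the Jacobian of $(F_1,\dots,F_r,G)$ obtained by bordering $\Delta$ with the column of $z_j$. The derivation $\cD_j$ has coefficients in $\cP_{2dE}$, it kills every $F_i$, and on the germs it acts as $\Delta\,\partial/\partial z_j$. If $G\in\cP_{q^{h'}}$ vanishes on $\Lambda_i$, then $\cD_jG$ vanishes on $\Lambda_{i+1}$. Now let $G\in\cP_{3\mu E}$ vanish on $\Lambda$. Its iterated derivatives under the $\cD_j$ of order less than $\mu$ lie in $\cP_{q^{h'}}$, so they all vanish on $\Lambda'$. As $\mu<p$, it follows that $G$ vanishes to order at least $\mu$ on every germ. In other words, the values of an element of $\cP_{3\mu E}$ on $\Lambda$ determine its jets of order less than $\mu$ on the germs. These jets therefore form an $\Fb$-space of dimension at most
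\[
(3B\mu E+1)\,q^{\Phi(h+\theta)+o(1)}.
\]

On the other hand, there are $g=q^{\Phi(h)+o(1)}$ lines in $\Lambda'$ and elements $f_1,\dots,f_g$ of the $\Fb(x)$-span of $\cP_E$ such that $f_i$ equals $1$ at the $i$th of these lines and $0$ at the others. The products $f_i^\mu z^\alpha$ with $|\alpha|<\mu$ lie in the span of $\cP_{2\mu E}$, and their jets are independent over $\Fb(x)$. So $\cP_{2\mu E}$ contains $g\binom{\mu-1+u}{u}$ elements with independent jets. Multiplying them by polynomials in $x$ of degree at most $B\mu E$, we see that the space of jets has dimension at least $B\mu E\,g\binom{\mu-1+u}{u}$. The lemma follows on comparing the two bounds.
\end{proof}

\subsection{The lines through a point}
For $s\in S$, let $W_s\subset\F_q^d$ be the set of slopes $a$ of the incidences of $X$ at $s$. For $a\in W_s$, let $V_D(s,a)\subset\Fb^d$ be the common kernel of the differentials at $a$ of all polynomials of degree at most $D$ vanishing on $W_s$. For $1\le i\le d$, let $D_i(s,a)\le q$ be the least $D$ for which this kernel has codimension at least $i$. These numbers are a local variant of Walsh's partial degrees~\cite{walsh}.

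By pigeonholing, there are numbers $D_i$ and a thick set $X'\subset X$ on which $D_i/2<D_i(s,a)\le D_i$ for all $i$. For fixed $s$, take general polynomials of degrees at most $D_1,\dots,D_d$ vanishing on $W_s$. They have independent differentials at each slope $a\in W_s$ coming from $X'$, so by B\'ezout's inequality there are at most $\prod D_i$ such slopes. Writing $v(h)=\#\{i:\ex D_i>h\}$, we conclude that
\begin{equation}\label{eq:bezout}
\ex|S|\ge\ell+c-\int_0^\infty v(h)\,dh.
\end{equation}
Note also that $\dim V_{2E}(s,a)\ge v(h)$ on $X'$.

\begin{lemma}\label{lem:tangent}
If $h<1-\beta$, then $2d-r\ge2v(h)$. If $1-\beta<h<1/e$, then $v(h)=0$.
\end{lemma}

\begin{proof}
In both cases $E<p$. The lines at which the elements of $\cP_{2E}$ vanishing on $\Lambda$ have differentials of rank greater than $r$ do not form a thick set. So we can fix a line $a$ at which this rank is $r$, and whose set $T$ of times in $X'$ has $\ex|T|=c$. All differentials below are evaluated at this line.

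Let $\Omega$ be the $\Fb(x)$-span of the $dF_i$. Each $\partial_xF_i$ lies in $\cP_{2E}$ and vanishes on $\Lambda$, so $\Omega$ is stable under $\partial_x$. Its reduced echelon basis therefore has derivative zero, that is, $\Omega$ is defined over $\Fb(x^p)$. Thus
\[
dF_1\wedge\dots\wedge dF_r=f(x)\,\pi(x^p),
\]
where $f$ is a nonzero polynomial and $\pi$ is a decomposable multivector whose entries are polynomials with no common zero. We have $\deg f\le rBE$ and $\deg\pi\le rBE/p$. For $\xi\in\Fb$, let $\Omega(\xi)$ be the space with Pl\"ucker vector $\pi(\xi)$, and let $U(\xi)\subset\Fb^{2d}$ be its annihilator, of dimension $2d-r$.

Remove from $T$ the at most $rB$ points at which $f$ vanishes to order greater than $E$. We still have $\ex|T|=c$. For $t\in T$, we claim that the covectors $(\partial_x^jdF_i)(t)$ with $0\le j\le E$ span $\Omega(t^p)$. To see this, express the $dF_i$ near $t$ in a frame depending only on $x^p$. The coefficients form a square matrix $M(x)$ whose determinant is $f$ times a unit, and $\partial_x$ acts only on $M$. If the claim failed, then, since $E<p$, some nontrivial constant combination of the columns of $M$ would vanish to order greater than $E$ at $t$. So would $f$, which is a contradiction.

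Let $s$ be the point of our line at time $t$. For $j\le E$, the polynomial $\partial_x^jF_i$ lies in $\cP_{2E}$ and vanishes on $\Lambda$. Fixing $(x,y)=s$ in it gives a polynomial in the slope, of degree at most $2E$, which vanishes on $W_s$. Its derivative at $a$ in a direction $\zeta$ is the value of $(\partial_x^jdF_i)(t)$ on $(\zeta,-t\zeta)$, and this is zero for $\zeta\in V_{2E}(s,a)$. With $L_x=\{(\zeta,-x\zeta):\zeta\in\Fb^d\}$, we have shown that
\begin{equation}\label{eq:meet}
\dim\bigl(U(t^p)\cap L_t\bigr)\ge v(h)\qquad\text{for all }t\in T.
\end{equation}

If $h>1-\beta$, then \eqref{eq:ends} and Lemma~\ref{lem:growth} force $r=2d$. Hence $U=0$ and $v(h)=0$.

Suppose $h<1-\beta$. The condition $\dim(U(\xi)\cap L_x)\ge v(h)$ is the vanishing of certain minors $R(x,\xi)$ of the linear map which sends $\zeta$ to the contraction of $\pi(\xi)$ with $(\zeta,-x\zeta)$. Each has degree at most $d$ in $x$, and at most $drBE/p<q/p$ in $\xi$. By \eqref{eq:meet}, the polynomial $R(\xi^{q/p},\xi)$ vanishes at $\xi=t^p$ for every $t\in T$. Its degree is at most $nq/p$, and $c>1-1/e$, so it is the zero polynomial. The bound on the degree in $\xi$ now gives $R=0$. Consequently $U(0)$ meets both $L_0$ and $L_1$ in dimension at least $v(h)$. As $L_0\cap L_1=0$, we get $2d-r\ge2v(h)$.
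\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lines} in large characteristic]
The function $v$ is nonincreasing, so by Lemma~\ref{lem:tangent} it vanishes for $h>1-\beta$. By Lemmas~\ref{lem:growth} and~\ref{lem:tangent}, $\Phi'\ge2v$ almost everywhere on $(0,1-\beta)$. Hence
\[
2\int_0^\infty v(h)\,dh\le\Phi(1-\beta)-\Phi(0)\le\ell-\gamma(\ell,\beta).
\]
By \eqref{eq:bezout}, $\ex|S|\ge c+(\ell+\gamma(\ell,\beta))/2$. Now let $\beta\to c$.
\end{proof}

\section{Proof of the $k$-plane bounds}\label{sec:kplane}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:type}]
For $c>1$, formula \eqref{eq:main} follows from \eqref{eq:ddl}. So let $c\le1$ and $m=\lceil q^c\rceil$.

For the lower bounds, suppose that $S$ has $m$ points on a translate of each $k$-dimensional subspace $W$, and fix such points for every $W$. Choose a uniformly random flag $U\subset W$ with $\dim U=k-1$. Given $W$, two distinct points among its $m$ are congruent modulo $U$ with probability less than $1/q$. As $m\le q$, with probability at least $1/2$ there are at most $2m$ ordered pairs of this kind. By Cauchy--Schwarz, the points then occupy at least $m/3$ cosets of $U$. Fix a $U$ for which this happens for at least half of the $W\supset U$. The image $S'$ of $S$ in $\F_q^n/U\cong\F_q^{n-k+1}$ has at least $m/3$ points on a line in at least half of all directions.

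Theorem~\ref{th:lines} with $\ell=n-k$ now gives the lower bound in \eqref{eq:main} for sequences of type $e$ and $c>1-1/e$. Counting pairs of points on the lines gives $|S'|^2\gtrsim q^{n-k}m^2$, which is the lower bound in Theorem~\ref{th:type}(2).

For the upper bounds, every $k$-dimensional subspace meets a fixed subspace of dimension $n-k+1$ in at least a line. Hence
\[
K(q,n,k,m)\le K(q,n-k+1,1,m).
\]
Example~\ref{ex:lattice} now gives the upper bound in \eqref{eq:main}. Example~\ref{ex:subfield} gives the upper bound in Theorem~\ref{th:type}(2), and shows that \eqref{eq:main} fails at $c=1-1/e$ whenever $q=Q^e$ with $e\ge2$ fixed. This proves Theorem~\ref{th:type}. The case $e=1$ is one direction of Theorem~\ref{th:main}. For the other, a sequence with large subfields has a subsequence on which $q=Q^e$ for a fixed $e\ge2$.
\end{proof}

\section{Examples}\label{sec:examples}

Both examples adapt constructions from \cite{wolff,zhang}. For $r\in\F_q$, put $\pi_r(u,v)=u+rv$. Suppose we are given sets $G_1,\dots,G_d\subset\F_q^2$, a set $R\subset\F_q$ and an element $\xi\notin R$. To each choice of $(u_i,v_i)\in G_i$ we attach the line $y=v+t(u+\xi v)$ in $\F_q^n$. At the time $t=1/(r-\xi)$ it passes through $y=t(u+rv)$. So there is a set of size at most
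\[
\sum_{r\in R}\ \prod_i|\pi_r(G_i)|
\]
with $|R|$ points on a line of each slope in $\prod_i\pi_\xi(G_i)$. If all slopes occur, then $n$ copies of this set, with the coordinates permuted, account for every direction.

\begin{example}\label{ex:lattice}
Let $q=Q^e$ have type $e$. Given $0<\alpha'<\alpha\le1$, we first find $A,R_0\subset\F_Q$ and $\xi_0\in\F_Q$ with
\[
|A+\xi_0A|=Q^{\alpha+o(1)},\qquad|R_0|=Q^{\alpha'+o(1)},\qquad|A+rA|\le Q^{(\alpha+\alpha')/2+o(1)}\quad(r\in R_0),
\]
and with $A+\xi_0A=\F_Q$ when $\alpha=1$. If $Q$ is prime, take $\xi_0=\lceil Q^{\alpha/2}\rceil$ and $A=\{0,\dots,\xi_0-1\}$, and let $R_0$ consist of the ratios of coprime positive integers up to $Q^{\alpha'/2}$. If $\F_Q=\F_p(z)$ has degree $N'\to\infty$, put $M=\lceil\alpha N'/2\rceil$ and $\xi_0=z^M$. Let $A$ consist of the polynomials in $z$ of degree less than $M$, and $R_0$ of the ratios of coprime monic polynomials in $z$ of degree $\lfloor\alpha'N'/2\rfloor$. In both cases the ratios are distinct in $\F_Q$, and the bound on $A+rA$ follows on clearing the denominator. We remove $\xi_0$ from $R_0$ if necessary.

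Using the trace $\Tr\colon\F_q\to\F_Q$, set
\[
G=\Tr^{-1}(A)\times A,\qquad R=\Tr^{-1}(R_0),\qquad\xi\in\Tr^{-1}(\xi_0).
\]
Then $\pi_r(G)=\Tr^{-1}(A+\Tr(r)A)$. For any $1-1/e<c<\theta\le1$, suitable $\alpha$ and $\alpha'$ therefore give
\[
|R|=q^{c+o(1)},\qquad|\pi_\xi(G)|=q^{\theta+o(1)},\qquad|\pi_r(G)|\le q^{(\theta+c)/2+o(1)}\quad(r\in R).
\]
Take $\theta=1$ in every coordinate, and increase $c$ by an arbitrarily small amount so that $|R|\ge q^c$. We get
\[
K(q,n,1,q^c)\le q^{c+(n-1)(1+c)/2+o(1)},
\]
a bound which is trivially true for $c=1$ as well.

The element $\xi_0$ chosen for $\alpha=1$ also serves for every smaller $\alpha$, so different values of $\theta$ can be mixed. Use $\theta=1$ in $\lfloor\ell\rfloor$ coordinates, $\theta=\ell-\lfloor\ell\rfloor$ in one more if $\ell$ is not an integer, and $\theta=0$ in the rest. Whenever $\theta\le c$, simply let $G_i$ be a set of $q^{\theta+o(1)}$ points with $v=0$; if $c=1$, take $R=\F_q\setminus\{\xi\}$. The resulting set attains the bound in Theorem~\ref{th:lines}.
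\end{example}

\begin{example}\label{ex:subfield}
Let $q=Q^e$, where $e\ge2$ and $Q$ is any prime power. Take $G_i=\{(v^Q,v):v\in\F_q\}$ and $\xi=0$. There are $(q-1)/(Q-1)\ge q/Q$ elements $r=-v^{Q-1}$ with $v\ne0$. For each of them the $\F_Q$-linear map $v\mapsto v^Q+rv$ has a nonzero kernel, so $|\pi_r(G_i)|\le q/Q$. Letting $R$ consist of $m$ such elements, we find
\[
K(q,n,1,m)\le n\,m\,(q/Q)^{n-1}\qquad\text{for integers }m\le q/Q.
\]
At $c=1-1/e$ this has exponent $cn$, which is smaller than Zhang's exponent by $(n-1)/(2e)$. For $e=2$ and $c\le1/2$ it has exponent $c+(n-1)/2$.
\end{example}

\end{document}
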